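\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\E}{\operatorname E}
\newcommand{\R}{\mathbb R}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prp}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem*{dfn*}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{A dimension-free Berry--Esseen theorem for balls and quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
Let $W_n$ be the normalized sum of $n$ independent copies of a random vector $X$ in $\R^d$ with zero mean and identity covariance, and let $Z$ be standard Gaussian. We prove that $|P(q(W_n)\le0)-P(q(Z)\le0)|\le C\kappa/\sqrt n$ for every polynomial $q$ of degree at most two. Here $C$ is an absolute constant and $\kappa=1+\sup\E|\ip{AX}X-\tr A|^{3/2}$, the supremum being over symmetric matrices of unit Hilbert--Schmidt norm. Under a variance bound for quadratic forms, this gives the rate $n^{-1/2}$ on all balls of a Hilbert space, with no dependence on the centre or on the eigenvalues of the covariance operator. If only the fourth moments of the one-dimensional marginals are bounded, we obtain the rate $\sqrt{d/n}$ and show that it is optimal. No dimension-free bound of this kind holds for cubic polynomials.
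\end{abstract}

\section{Introduction}
The Berry--Esseen theorem bounds the error in the central limit theorem on the line by a standardized third moment divided by $\sqrt n$. In several dimensions, the error depends on the class of sets on which it is measured. Let $X,X_1,X_2,\ldots$ be independent and identically distributed random elements of a separable Hilbert space with zero mean and covariance operator $\Sigma$. Put $W_n=n^{-1/2}(X_1+\ldots+X_n)$ and let $Z$ be Gaussian with the same mean and covariance. The classical object of study is the error on balls,
$$
\delta_n(a)=\sup_{r\ge0}\bigl|P(|W_n-a|\le r)-P(|Z-a|\le r)\bigr|.
$$
For a statistical test based on the norm, the centre $a=0$ governs the size and the other centres govern the power.

Using the symmetrization method of G\"otze~\cite{gotze1979}, Yurinskii~\cite{yurinskii} obtained $\delta_n(a)=O(n^{-1/2})$ under a third moment condition. In the sharp form due to Zalesskii, Sazonov, and Ulyanov~\cite{zsu}, the constant grows with $|a|$ and depends on the six largest eigenvalues of $\Sigma$. The examples of Senatov~\cite{senatov} show that this cannot be avoided in bounds expressed through moments of $|X|$. Bentkus and G\"otze~\cite{bg1997} and G\"otze and Zaitsev~\cite{gz2014} reach the rate $n^{-1}$ for centred balls, again with constants that depend on the eigenvalues.

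Such constants are a serious obstacle when the dimension $d$ grows with $n$. For $\Sigma=I$, Bentkus~\cite{bentkus2003} proved that $\sup_a\delta_n(a)\le C\E|X|^3/\sqrt n$, a bound of order at least $d^{3/2}/\sqrt n$. Under fourth moment conditions, Fang and Koike~\cite{fk2024} reduce this to $d/\sqrt n$ up to a logarithm. For centred balls they also give a bound that tends to zero in the optimal range $d=o(n)$, but its dependence on $n$ is not optimal. Bounds that need no assumption on the dimension or on the eigenvalues are available too, at the slow rate $n^{-1/14}$ (see Xu, Zhang, and Wu~\cite{xzw} and Huang, Liu, Duncan, and Gandy~\cite{hldg}). Two questions remain. Can the rate $n^{-1/2}$ hold uniformly over all centres, covariance operators and dimensions? What is the correct joint dependence on $d$ and $n$ when only the marginal moments are bounded?

In this paper, we answer both questions. We do so for the class of all quadrics $\{q\le0\}$, where $q$ is a polynomial of degree at most two, of any rank and signature. Our main result (Theorem~\ref{thm:main} in Section~\ref{sec:main}) bounds the error on this class by an absolute constant times an affine invariant Lyapunov ratio. It follows (Theorem~\ref{thm:hilbert}) that
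$$
\sup_a\delta_n(a)\le C\sqrt{\frac{1+K}n}
\qquad\text{whenever}\qquad
\Var\ip{AX}X\le K\|\Sigma^{1/2}A\Sigma^{1/2}\|^2_{\mathrm{HS}}
$$
for all symmetric operators $A$ of finite rank. This condition holds, for instance, for every linear image of a sequence of independent standardized variables with bounded fourth moments. If we assume only that the marginals have bounded kurtosis, then the error is $O(\sqrt{d/n})$, and Theorem~\ref{thm:lower} shows that this order is attained on Euclidean balls.

The proof is a Lindeberg replacement in which different directions are treated on different scales. A bounded number of directions contain the largest eigenvalues and the linear part of $q$. For them we use induction on $n$, as in Bolthausen~\cite{bolthausen}, G\"otze~\cite{gotze1991} and Bentkus~\cite{bentkus2003}. All the other directions are treated together as a perturbation of the value of $q$. For them we use the symmetrization and block splitting devices of G\"otze~\cite{gotze1979}. An interpolation inequality joins the two estimates without a logarithmic loss. We measure the distance to the surface $\{q=0\}$ by comparing $q$ with its gradient, as in Kane~\cite{kane}.

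Section~\ref{sec:pre} introduces the Lyapunov ratio and contains two Fourier estimates. In Section~\ref{sec:smooth}, we compare smoothed versions of $W_n$ and $Z$. The main results are stated and proved in Section~\ref{sec:main}.

\section{Preliminaries}\label{sec:pre}
\subsection{The Lyapunov ratio}
Unless stated otherwise, $X$ takes values in $\R^d$, has zero mean and identity covariance, and $\E|X|^3<\infty$. The vector $Z$ is standard Gaussian. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the Hilbert--Schmidt norm and $s_1(A)\ge s_2(A)\ge\ldots$ for the singular values of a matrix $A$. The notation $a\lesssim b$ means that $a\le Cb$ with an absolute constant $C$. The characteristic function of a random vector $Y$ is denoted by $\varphi_Y$.

For a symmetric matrix $A$, let $Q_A=\ip{AX}X-\tr A$. Define
\begin{equation}\label{eq:L}
\gamma=\sup_{|w|=1}\E|\ip Xw|^3,\qquad
L_n=\frac\gamma{\sqrt n}+\sup_{\|A\|\le1,\ \|B\|\le1}\E\Bigl[|Q_A|\min\Bigl(1,\frac{|Q_A|}n+\frac{|BX|}{\sqrt n}\Bigr)\Bigr].
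\end{equation}
Observe that $L_n\ge n^{-1/2}$ and that $L_N\le10L_n$ for $N\ge n/10$. The singular value decomposition and Minkowski's inequality in $L_{3/2}$ give
\begin{equation}\label{eq:BX}
\E|BX|^3\le\gamma\|B\|^3.
\end{equation}

Proposition~\ref{prp:L} estimates $L_n$ in terms of the simpler quantities
$$
\kappa_3=1+\sup_{\|A\|\le1}\E|Q_A|^{3/2},\qquad
\kappa_4=1+\sup_{\|A\|\le1}\E Q_A^2,\qquad
\mu_4=\sup_{|w|=1}\E\ip Xw^4.
$$
\begin{prp}\label{prp:L}
We have that $L_n\lesssim\kappa_3/\sqrt n$ and $\min(1,L_n)\lesssim\sqrt{\kappa_4/n}$. Moreover, $\kappa_3\lesssim\E|X|^3$ and $\kappa_4\le1+\mu_4d$.
\end{prp}
\begin{proof}
For a unit vector $w$, we have $\ip Xw^2=1+Q_{w\otimes w}$. Hence $\gamma\lesssim\kappa_3$ and $\gamma^2\le\mu_4\le\kappa_4$. By H\"older's inequality, \eqref{eq:BX} and $\min(1,x)\le\sqrt x$, the expectation in the definition of $L_n$ is at most $(\kappa_3+\kappa_3^{2/3}\gamma^{1/3})/\sqrt n$. By the Cauchy--Schwarz inequality, it is also at most $\kappa_4/n+\sqrt{\kappa_4/n}$.

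If $\|A\|\le1$, then $|Q_A|\le|X|^2+\sqrt d$. Since $\E|X|^3\ge d^{3/2}$, the bound on $\kappa_3$ follows. Diagonalizing $A$, we obtain $(\E Q_A^2)^{1/2}\le\sqrt{\mu_4}\sum_js_j(A)\le\sqrt{\mu_4d}$.
\end{proof}

The induction requires a class slightly larger than the quadrics. Let $\mathcal Q$ consist of the sets
\begin{equation}\label{eq:class}
\{x\in\R^d:q(x)\le0,\ \ip xu\in J\},\qquad q(x)=\ip{Ax}x+\ip bx+c,
\end{equation}
where $A$ is symmetric, $|u|=1$ and $J\subset\R$ is an interval, possibly unbounded. This class is invariant under translations and dilations. We denote
$$
\Delta_n=\sup_{D\in\mathcal Q}|P(W_n\in D)-P(Z\in D)|.
$$
The one-dimensional Berry--Esseen theorem implies that
\begin{equation}\label{eq:slab}
P(\ip{W_n}u\in J)\lesssim|J|+L_n,
\end{equation}
where $|J|$ is the length of $J$.

\subsection{Characteristic functions of quadratic polynomials}
Throughout the paper, $m=80$. Let $E$ be a subspace of $\R^d$ with $\dim E\le m+2$. We write $\Pi$ for the orthogonal projection onto $E$ and put $\Pi^\perp=I-\Pi$.
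\begin{dfn*}
A symmetric matrix $A$ is \emph{admissible} for $E$ if
\begin{equation}\label{eq:adm}
\|A\Pi^\perp\|\le2\qquad\text{and}\qquad\sum_j\min\bigl(s_j^2(A),1/m\bigr)\ge\frac12.
\end{equation}
\end{dfn*}
No upper bound is imposed on the restriction of $A$ to $E$. We shall use the second condition through the inequality
\begin{equation}\label{eq:product}
\prod_j(1+ts_j^2)\ge(1+t/m)^{m\sum_j\min(s_j^2,1/m)},\qquad t\ge0,
\end{equation}
which follows from the concavity of $x\mapsto\log(1+tx)$ on $[0,1/m]$.

\begin{prp}\label{prp:gauss}
Let $q$ be a quadratic polynomial whose matrix $A$ is admissible. Let $G$ be standard Gaussian on a subspace of codimension at most two, and let $1/5\le\sigma\le1$. Then, for every $x\in\R^d$, the variable $q(x+\sigma G)$ has a density which, together with its first three derivatives, is bounded by an absolute constant.
\end{prp}
\begin{proof}
The compression $A_0$ of $A$ to the subspace differs from $A$ by a matrix of rank at most four. Hence $s_j(A_0)\ge s_{j+4}(A)$ and $\sum_j\min(s_j^2(A_0),1/m)\ge1/4$. Whatever the linear part of $q$ is, we have
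$$
|\E e^{i\tau q(x+\sigma G)}|\le\prod_j\bigl(1+4\sigma^4\tau^2s_j^2(A_0)\bigr)^{-1/4}\lesssim(1+\tau^2)^{-5}
$$
by \eqref{eq:product}. The claim follows by Fourier inversion.
\end{proof}

For sums, such decay may fail because of lattice effects in the directions with large eigenvalues. We remove these effects by adding band-limited noise. Let $k$ be the probability density on $\R$ proportional to $(\sin(s/8)/s)^8$. Its Fourier transform vanishes outside $[-1,1]$, its third absolute moment is finite, and its derivatives are integrable. An \emph{$E$-noise} is a random vector in $E$ whose coordinates in a fixed orthonormal basis are independent with density $k$. All auxiliary random elements are taken to be independent of each other and of $\{X_i\}$ and $Z$.

From now on, $\varepsilon$ is a number such that
\begin{equation}\label{eq:eps}
40L_n\le\varepsilon\le1/2.
\end{equation}
In particular, $\varepsilon\ge n^{-1/2}$ and $n\ge6400$.

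\begin{prp}\label{prp:cf}
Let $A$ be admissible for $E$, let $V$ be a sum of $N\ge n/10$ of the vectors $X_i/\sqrt n$, and let $\zeta$ be an $E$-noise. Then $Y=V+\varepsilon\zeta$ satisfies
$$
\bigl|\E\exp\bigl(i\tau\ip{AY}Y+i\ip wY\bigr)\bigr|\lesssim(1+|\tau|)^{-5}
$$
for all $|\tau|\le1/\varepsilon$ and all $w\in\R^d$.
\end{prp}
\begin{proof}
Since $|\varphi_X(\omega)|^2\le1-|\omega|^2+\frac43\gamma|\omega|^3$, condition~\eqref{eq:eps} shows that a sum $S$ of $N'$ of the vectors $X_i/\sqrt n$ satisfies
\begin{equation}\label{eq:cfsum}
|\varphi_S(\omega)|\le\exp\Bigl(-\frac{N'|\omega|^2}{4n}\Bigr)\qquad\text{for }|\omega|\le14/\varepsilon.
\end{equation}

We may assume that $M=|\tau|\ge400$. Write $V=V_0+V_1+\ldots+V_{10}$, where each of $V_1,\ldots,V_{10}$ has $\lceil n/M\rceil\le2n/M$ summands. Then $V_0$ has at least $n/20$ summands. Call a vector $x$ \emph{good} if $|\Pi^\perp Ax|\le M^{-1/4}$. By Chebyshev's inequality and \eqref{eq:adm}, each of $V_1,\ldots,V_{10}$ fails to be good with probability at most $8M^{-1/2}$. Hence the event that none of them is good contributes $O(M^{-5})$.

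Split the complementary event according to the first index $j$ for which $V_j$ is good, and condition on the other nine groups. This changes only the affine part of the phase. It therefore suffices to estimate
$$
T=\E\bigl[\mathbf 1\{V_j\text{ is good}\}\exp\bigl(i\tau\ip{A(U+V_j)}{U+V_j}+i\ip w{U+V_j}\bigr)\bigr],\qquad U=V_0+\varepsilon\zeta,
$$
uniformly in $w$. Let $V_j'$ be an independent copy of $V_j$ and put $\omega=2\tau A(V_j-V_j')$. The Cauchy--Schwarz inequality with respect to $U$ gives
$$
|T|^2\le\E\bigl[\mathbf 1\{V_j\text{ and }V_j'\text{ are good}\}\,|\varphi_U(\omega)|\bigr].
$$
If both vectors are good, then $|\Pi^\perp\omega|\le4/\varepsilon$. If $\varphi_{\varepsilon\zeta}(\omega)\ne0$, then $|\Pi\omega|\le\sqrt{m+2}/\varepsilon$. Thus $|\omega|\le14/\varepsilon$ wherever the integrand is non-zero, and \eqref{eq:cfsum} yields
$$
|T|^2\le\E\exp\bigl(-M^2|A(V_j-V_j')|^2/20\bigr).
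$$

By \eqref{eq:adm}, we can decrease the moduli of the eigenvalues of $A$ to obtain a symmetric matrix $B$ with $|Bx|\le|Ax|$ for all $x$, $s_1^2(B)\le1/m$ and $\|B\|^2=1/2$. Let $G$ be standard Gaussian in $\R^d$. Using \eqref{eq:cfsum} once more, together with $M\le1/\varepsilon$, we obtain
\begin{align*}
|T|^2&\le\E\exp\bigl(-M^{3/2}|B(V_j-V_j')|^2/2\bigr)=\E|\varphi_{V_j}(M^{3/4}BG)|^2\\
&\le\E\exp\bigl(-M^{1/2}|BG|^2/2\bigr)+P(|BG|>14M^{1/4}).
\end{align*}
By \eqref{eq:product}, the first term is at most $(1+M^{1/2}/m)^{-m/4}\lesssim M^{-10}$. The second term is also $O(M^{-10})$, because $\E|BG|^{40}\lesssim1$.
\end{proof}

\section{Smoothed sums}\label{sec:smooth}
In this section, we compare $W_n$ with $Z$ after noise has been added in $E$ and to the value of the polynomial. We continue to assume \eqref{eq:eps} and denote
$$
\bar\Delta=\max_{n/10\le N<n}\Delta_N,\qquad\ell=\log(1/\varepsilon).
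$$
Let $\zeta$ now be the sum of eight independent $E$-noises, and let $\zeta_0$ and $\zeta_1$ have density $k$.

\begin{prp}\label{prp:smooth}
Let $q$, $u$ and $J$ be as in \eqref{eq:class}. Suppose that $A$ is admissible for $E$ and that $b,u\in E$. For a random vector $Y$, put
$$
p(Y)=P\bigl(q(Y+\varepsilon\zeta)+\varepsilon\zeta_0\le0,\ \ip{Y+\varepsilon\zeta}u\in J\bigr).
$$
Then $|p(W_n)-p(Z)|\lesssim\varepsilon+L_n\bar\Delta/\varepsilon$.
\end{prp}

The proof relies on a derivative estimate. For an interval $J$ with $|J|\le2/\varepsilon$, set
$$
g(s)=P(s+\varepsilon\zeta_0\le0),\qquad h(s)=P(s+\varepsilon\zeta_1\in J),
$$
and, for $0\le t\le1$, define
$$
\Gamma(t)=1+\frac{\bar\Delta}{(\varepsilon+\sqrt t)^3}+\frac{\bar\Delta^{1/4}\ell}{(\varepsilon+\sqrt t)^2}.
$$

\begin{lemma}\label{lemma:block}
Let $Y=V+\frac12\sqrt t\,G+\varepsilon\zeta'+\varepsilon\zeta''$, where $G$ is standard Gaussian, $\zeta'$ and $\zeta''$ are $E$-noises, and $V$ is a sum of $N<n$ of the vectors $X_i/\sqrt n$. If $t<1/2$, assume that $N\ge n/10$. Let $q$ have an admissible matrix and an arbitrary affine part. Then all derivatives of order at most three of
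$$
\Theta(z,r)=\E\bigl[g(q(Y+z)+r)\,h(\ip{Y+z}u)\bigr],\qquad z\in E,\ r\in\R,
$$
are $O(\Gamma(t))$, uniformly in $z$ and $r$.
\end{lemma}
\begin{proof}
Let $\partial_z^a$ denote a derivative of order $a\le3$ along unit vectors of $E$.

Suppose first that $Y$ has an independent Gaussian summand with covariance $I/10$. Write this summand as $(G_1+G_2)/\sqrt{20}$, where $G_1$ and $G_2$ are standard Gaussian. We transfer the derivatives in $z$ to the density of $G_1$. We then condition on everything except the component of $G_2$ orthogonal to $u$, which makes the factor $h$ constant. Proposition~\ref{prp:gauss} gives
\begin{equation}\label{eq:gaussder}
|\partial_z^a\partial_r^j\Theta|\lesssim1,\qquad a\le3,\ j\le4.
\end{equation}
This proves the lemma for $t\ge1/2$.

Now let $t<1/2$. Define $\Theta_0$ by replacing $V$ with a Gaussian vector of the same covariance. Then $\Theta_0$ satisfies \eqref{eq:gaussder}. The vector $\frac12\sqrt t\,\Pi G+\varepsilon\zeta'$ is independent of the remaining part of $Y$. Its density $f$ on $E$ satisfies
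\begin{equation}\label{eq:f}
\int_E|\partial^af|\lesssim(\varepsilon+\sqrt t)^{-a},
\end{equation}
and we transfer the derivatives in $z$ to $f$. When all the other variables are fixed, the integrand is, as a function of $V$, an average of indicators of sets from $\mathcal Q$. Therefore
\begin{equation}\label{eq:order0}
|\partial_z^a(\Theta-\Theta_0)|\lesssim\bar\Delta(\varepsilon+\sqrt t)^{-a}.
\end{equation}

Next, we can write
$$
g^{(4)}(s)=\int_{|\tau|\le1/\varepsilon}e^{i\tau s}\alpha(\tau)\,\mathrm d\tau,\qquad
h(s)=\int_{|\sigma|\le1/\varepsilon}e^{i\sigma s}\beta(\sigma)\,\mathrm d\sigma,
$$
where $|\alpha(\tau)|\le|\tau|^3$ and $|\beta(\sigma)|\le\min(|J|,2/|\sigma|)$. The integral of $|\beta|$ over $|\sigma|\le1/\varepsilon$ is thus $O(\ell)$. Using \eqref{eq:f} and applying Proposition~\ref{prp:cf} to $V+\varepsilon\zeta''$, we obtain $|\partial_z^a\partial_r^4\Theta|\lesssim\ell(\varepsilon+\sqrt t)^{-a}$. Hence
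\begin{equation}\label{eq:order4}
|\partial_z^a\partial_r^4(\Theta-\Theta_0)|\lesssim\ell(\varepsilon+\sqrt t)^{-a}.
\end{equation}
The Landau--Kolmogorov inequality on the line states that $\sup|F^{(j)}|\lesssim(\sup|F|)^{1-j/4}(\sup|F^{(4)}|)^{j/4}$. Combining it with \eqref{eq:order0}, \eqref{eq:order4} and $\bar\Delta\le1$, we get
$$
|\partial_z^a\partial_r^j(\Theta-\Theta_0)|\lesssim\bar\Delta^{1/4}\ell(\varepsilon+\sqrt t)^{-a},\qquad1\le j\le3.
$$
If $a+j\le3$ and $j\ge1$, then $a\le2$, so this bound is $O(\Gamma(t))$. For $j=0$ we use \eqref{eq:order0}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prp:smooth}]
By Chebyshev's inequality, replacing $J$ with $J\cap[-1/\varepsilon,1/\varepsilon]$ changes $p(W_n)$ and $p(Z)$ by $O(\varepsilon^2)$. By \eqref{eq:slab}, replacing the indicator of this interval with $h$ changes them by $O(\varepsilon)$. It remains to compare $\E F(W_n+\varepsilon\zeta)$ with $\E F(Z+\varepsilon\zeta)$, where $F(x)=g(q(x))h(\ip xu)$.

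We replace the summands one at a time. Fix $1\le i\le n$, put $t=t_i=(n-i)/n$ and
$$
U=n^{-1/2}(X_1+\ldots+X_{i-1})+\sqrt t\,G+\varepsilon\zeta.
$$
We have to compare the values of $\E F(U+\xi)$ for $\xi=X_i/\sqrt n$ and for $\xi=Z/\sqrt n$. In both cases let
$$
z=\Pi\xi,\qquad v=2A\Pi^\perp\xi,\qquad r=\ip{\Pi^\perp A\Pi^\perp\xi}\xi-\mu,\qquad\mu=\tr(\Pi^\perp A\Pi^\perp)/n.
$$
Since $b,u\in E$, we have $\E F(U+\xi)=\E\Psi(z,v,r)$, where, for deterministic arguments,
$$
\Psi(z,v,r)=\E\bigl[g\bigl(q(U+z)+\mu+\ip v{U+z}+r\bigr)\,h(\ip{U+z}u)\bigr].
$$

We claim that all derivatives of $\Psi$ of order at most three along unit vectors are $O(\Gamma(t))$ for $|z|\le1$. In distribution, $U=Y_1+Y_2+Y_3+Y_4$ with four independent blocks of the form considered in Lemma~\ref{lemma:block}. Indeed, $\lfloor(i-1)/4\rfloor\ge n/10$ if $t<1/2$. Differentiate first in $v$ and $r$. A derivative in $v$ along a unit vector $w$ differentiates $g$ and produces the factor
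$$
\ip wz+\ip w{Y_1}+\ldots+\ip w{Y_4}.
$$
There are at most three such factors. After we multiply them out, every resulting product omits at least one of the four blocks. Condition on the other three. The conditional expectation is then the product multiplied by a derivative in $r$ of a function $\Theta$ from Lemma~\ref{lemma:block}, because only the affine part of $q$ and the position of $J$ have changed. The derivatives in $z$ are taken by the Leibniz rule. Rosenthal's inequality gives $\E|\ip w{Y_j}|^3\lesssim1+\gamma/\sqrt n\lesssim1$, so the claim follows from H\"older's inequality and Lemma~\ref{lemma:block}.

Let $\Psi_2(z,v)$ be the second order Taylor polynomial of $\Psi(z,v,0)$ at the origin, and put $\nu=|z|+|v|$. Then
\begin{equation}\label{eq:taylor}
|\Psi(z,v,r)-\Psi_2(z,v)-r\,\partial_r\Psi(0,0,0)|\lesssim\Gamma(t)\bigl[\nu^3+|r|\min(1,|r|+\nu)\bigr].
\end{equation}
For $\nu\le1$, this follows from Taylor's formula at $r=0$ and from integrating the bound
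$$
|\partial_r\Psi(z,v,r')-\partial_r\Psi(0,0,0)|\lesssim\Gamma(t)\min(1,|r'|+\nu)
$$
over $r'$ between $0$ and $r$. For $\nu>1$, we estimate the terms on the left-hand side separately, using $|\Psi|\le1$.

For both choices of $\xi$, we have $\E r=0$ and the value of $\E\Psi_2(z,v)$ is the same. By \eqref{eq:adm} and $\dim E\le m+2$, we have $\|\Pi^\perp A\Pi^\perp\|\le2$ and $\nu\lesssim|B\xi|$ for a matrix $B$ with $\|B\|\le1$. By \eqref{eq:L} and \eqref{eq:BX}, the expectation of the bracket in \eqref{eq:taylor} is $O(L_n/n)$ for $\xi=X_i/\sqrt n$. For Gaussian $\xi$, it is $O(n^{-3/2})$, which is also $O(L_n/n)$. Since $1/n\le\varepsilon^2$, the total error of the $n$ replacements is at most a constant times
$$
\frac{L_n}n\sum_{i=1}^n\Gamma(t_i)\lesssim L_n\Bigl(1+\frac{\bar\Delta}\varepsilon+\bar\Delta^{1/4}\ell^2\Bigr).
$$
Finally, $\bar\Delta^{1/4}\ell^2\le1+\bar\Delta\ell^8\lesssim1+\bar\Delta/\varepsilon$ and $L_n\le\varepsilon$.
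\end{proof}

\section{Main results}\label{sec:main}
\subsection{Berry--Esseen bounds}
In the following statements, $C$ and $c$ are positive absolute constants.

\begin{thm}\label{thm:main}
Suppose that $X$ is a random vector in $\R^d$ with zero mean, identity covariance and $\E|X|^3<\infty$. Then $\Delta_n\le CL_n$ for all $n\ge1$. In particular,
$$
\sup_q|P(q(W_n)\le0)-P(q(Z)\le0)|\le CL_n,
$$
where the supremum is over all real polynomials of degree at most two.
\end{thm}

Proposition~\ref{prp:L} turns this into explicit rates.
\begin{cor*}
Under the conditions of Theorem~\ref{thm:main}, we have that
$$
\Delta_n\le\frac{C\kappa_3}{\sqrt n},\qquad
\Delta_n\le C\sqrt{\frac{\kappa_4}n}\qquad\text{and}\qquad
\Delta_n\le C\sqrt{\frac{\mu_4d}n}.
$$
\end{cor*}
Since $\kappa_3\lesssim\E|X|^3$, the first inequality contains the bound of Bentkus~\cite{bentkus2003} for balls. The second one passes to infinite dimension.

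\begin{thm}\label{thm:hilbert}
Let $X$ be a random element of a real separable Hilbert space with $\E X=0$, $\E|X|^2<\infty$ and covariance operator $\Sigma$. Let $Z$ be a centred Gaussian element with covariance operator $\Sigma$. Suppose that
\begin{equation}\label{eq:var}
\Var\ip{AX}X\le K\|\Sigma^{1/2}A\Sigma^{1/2}\|^2
\end{equation}
for all symmetric operators $A$ of finite rank. Then
$$
\sup_{a,\,r}\bigl|P(|W_n-a|\le r)-P(|Z-a|\le r)\bigr|\le C\sqrt{\frac{1+K}n}.
$$
\end{thm}
\begin{remark}
Let $X=\sum_j\theta_jv_j$, where $\sum_j|v_j|^2<\infty$ and $\{\theta_j\}$ are independent with zero means, unit variances and $\E\theta_j^4\le\mu$. Expanding the variance shows that \eqref{eq:var} holds with $K=\max(2,\mu-1)$. The vectors $v_j$ need not be orthogonal. If an isotropic vector in $\R^d$ satisfies the Poincar\'e inequality $\Var f(X)\le C_P\E|\nabla f(X)|^2$, then \eqref{eq:var} holds with $K=4C_P$ for all its linear images.
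\end{remark}
\begin{remark}
Condition~\eqref{eq:var} controls the standardized moments in all directions, including those of small variance. It is not implied by moment conditions on $|X|$. For this reason, Theorem~\ref{thm:hilbert} is consistent with the lower bounds of Senatov~\cite{senatov}.
\end{remark}

The third inequality of the corollary is optimal in $d$ and $n$ simultaneously. Consequently, \eqref{eq:var} cannot be replaced by a bound on the marginal moments.
\begin{thm}\label{thm:lower}
For every $d\ge1$, there is a random vector $X$ in $\R^d$ with zero mean, identity covariance and $\mu_4\le13$ such that, for all $n\ge d$,
$$
\sup_{a,\,r}\bigl|P(|W_n-a|\le r)-P(|Z-a|\le r)\bigr|\ge c\sqrt{d/n}.
$$
\end{thm}
\begin{remark}
Theorem~\ref{thm:main} fails for polynomials of degree three. Let the coordinates of $X$ be independent copies of a bounded standardized variable with third moment $\mu>0$. Then $\kappa_4$ is bounded uniformly in $d$. For $p(x)=\sum_jx_j^3$, we have $\E p(W_n)=\mu d/\sqrt n$ and $\E p(Z)=0$, while both variances are $O(d)$. By Chebyshev's inequality, the Kolmogorov distance between $p(W_n)$ and $p(Z)$ tends to one as $d/n\to\infty$.
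\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:hilbert}]
Let $\{e_j\}$ be an orthonormal system of eigenvectors of $\Sigma$ with positive eigenvalues $\sigma_j^2$ that spans the closure of its range. Both $X$ and $Z$ belong to this closure almost surely. By \eqref{eq:var}, the isotropic vector $(\ip X{e_j}/\sigma_j)_{j\le d}$ has $\kappa_4\le1+K$. Let $a_0$ be the projection of $a$ onto the kernel of $\Sigma$. The corollary applies to the sets
$$
\Bigl\{x:|a_0|^2+\sum_{j\le d}\ip{x-a}{e_j}^2\le r^2\Bigr\}.
$$
Within the closure of the range of $\Sigma$, these sets decrease to the ball as $d$ increases.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
The proof has three parts. We first normalize the polynomial. We then estimate the probability that $W_n$ is close to the surface $\{q=0\}$. Finally, we remove the smoothing and close the induction. Condition~\eqref{eq:eps} is assumed until $\varepsilon$ is chosen in the last part.

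\subsubsection*{Normalization}
We may suppose that $d\ge m$. Otherwise we append independent standard Gaussian coordinates to obtain a vector in $\R^m$. By Proposition~\ref{prp:L}, its Lyapunov ratio is $O(\gamma/\sqrt n)$.

Fix a set $D$ of the form \eqref{eq:class}. The sets $\{q(x)\le(1+|x|^2)/j\}$ decrease to $\{q\le0\}$ as $j\to\infty$, so we may suppose that $A$ is invertible. Let $e_1,\ldots,e_d$ be orthonormal eigenvectors of $A$ with eigenvalues $|\lambda_1|\ge\ldots\ge|\lambda_d|>0$. Multiplying $q$ by a positive number, we arrange that
\begin{equation}\label{eq:norm}
m\lambda_m^2+\sum_{j>m}\lambda_j^2=1.
\end{equation}
Let $E$ be the span of $e_1,\ldots,e_m,b,u$. Since $\lambda_m^2\le1/m$, equation~\eqref{eq:norm} gives
\begin{equation}\label{eq:room}
\|A\Pi^\perp\|\le1,\qquad\sum_j\min(\lambda_j^2,1/m)\ge1.
\end{equation}
Mirsky's inequality~\cite{mirsky} states that $\sum_j(s_j(A)-s_j(\tilde A))^2\le\|A-\tilde A\|^2$. Together with \eqref{eq:room}, it shows that every symmetric matrix $\tilde A$ with $\|\tilde A-A\|\le1/4$ is admissible for $E$.

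\subsubsection*{Neighbourhoods of the surface}
For $\eta>0$, define
$$
S(\eta)=\{x:|q(x)|\le\eta|\Pi\nabla q(x)|+\eta^2|\lambda_1|+\eta\}.
$$
\begin{lemma}\label{lemma:shell}
If $\eta\ge\varepsilon$, then $P(Z\in S(\eta))\lesssim\eta$ and $P(W_n\in S(\eta))\lesssim\eta+L_n\bar\Delta/\varepsilon$.
\end{lemma}
\begin{proof}
We may assume that $\eta$ is smaller than any given absolute constant. Let $b'$ be the component of $b$ orthogonal to $e_1,\ldots,e_m$. Complete these vectors to an orthonormal basis of $E$ by $f_1$ and $f_2$ in such a way that $b'=|b'|f_1$; a vector that is not needed is taken to be zero. By \eqref{eq:norm}, $|Af_i|\le1$. Put
$$
R(x)=\ip{Af_1}x^2+\ip{Af_2}x^2,
$$
and write $\partial_j$ for the derivative along $e_j$. Since $\partial_{f_i}q(x)=\ip{b'}{f_i}+2\ip{Af_i}x$, we have
\begin{equation}\label{eq:grad}
|\Pi\nabla q|\le\sum_{j=1}^m|\partial_jq|+|b'|+2+R
\qquad\text{and}\qquad
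|b'|\le|\partial_{f_1}q|+1+R.
\end{equation}
For $z\in E$, we also have
\begin{equation}\label{eq:shift}
|q(x+z)-q(x)|\le|z||\Pi\nabla q(x)|+|\lambda_1||z|^2,\qquad
|\Pi\nabla q(x+z)-\Pi\nabla q(x)|\le2|\lambda_1||z|.
\end{equation}

With probability at least $1/2$, both $|\zeta|$ and $|\zeta_0|$ are bounded by an absolute constant. By \eqref{eq:grad} and \eqref{eq:shift}, on this event $x\in S(\eta)$ implies that $(x+\varepsilon\zeta,\varepsilon\zeta_0)$ belongs to one of the sets
\begin{align*}
T_0&=\bigl\{(x,r):|q(x)+r|\le C_0\eta\bigl(\eta|\lambda_1|+|b'|+1+R(x)\bigr)\bigr\},\\
T_j&=\bigl\{(x,r):|q(x)+r|\le C_0\eta|\partial_jq(x)|\bigr\},\qquad1\le j\le m,
\end{align*}
where $C_0$ is an absolute constant. Hence, for $Y=W_n$ and for $Y=Z$,
\begin{equation}\label{eq:cover}
P(Y\in S(\eta))\le2\sum_{j=0}^mP\bigl((Y+\varepsilon\zeta,\varepsilon\zeta_0)\in T_j\bigr).
\end{equation}

We first show that each term is $O(\eta)$ for $Y=Z$. By the second inequality in \eqref{eq:grad}, it is enough to consider three types of events, where $x=Z+\varepsilon\zeta$ and $r=\varepsilon\zeta_0$.
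\begin{enumerate}
\item[(i)] The event $|q(x)+r|\le C\eta|\partial_eq(x)|$ for a unit vector $e$. On a line parallel to $e$, the function $q+r$ is a polynomial $p$ of degree at most two, which is almost surely not identically zero. If $|p(s)|\le C\eta|p'(s)|$, then $s$ is within $2C\eta$ of a complex root of $p$. The conditional probability is therefore $O(\eta)$.
\item[(ii)] The event $|q(x)+r|\le C\eta^2|\lambda_1|$. On a line parallel to $e_1$, the leading coefficient of $p$ is $\lambda_1$. Hence $s$ must be within $\sqrt C\eta$ of a root, and the probability is again $O(\eta)$.
\item[(iii)] The event $|q(x)+r|\le C\eta(1+R(x))$. Condition on $\zeta$, on $\zeta_0$ and on the projection of $Z$ onto the span of $Af_1$ and $Af_2$. This fixes $R(x)$. By Proposition~\ref{prp:gauss}, the probability is at most a constant times $\eta\E(1+R(x))\lesssim\eta$.
\end{enumerate}

Now we pass from $Z$ to $W_n$. Since $\zeta_0$ has a density, there is no need to distinguish strict and non-strict inequalities in $r$. The indicator of $T_0$ is a difference of two indicators of the form $\mathbf 1\{\tilde q(x)+r\le0\}$. Here $\tilde q$ has linear coefficient $b$, and its matrix differs from $A$ by at most $2C_0\eta\le1/4$ in norm, so it is admissible. On each of the two half-spaces determined by the sign of $\partial_jq(x)=2\lambda_j\ip x{e_j}+\ip b{e_j}$, the indicator of $T_j$ is a similar difference with $\tilde q=q\pm C_0\eta\,\partial_jq$. These polynomials have matrix $A$ and linear coefficient in $E$, and the normal $e_j$ of the half-spaces belongs to $E$. Thus Proposition~\ref{prp:smooth} applies to all these sets, with the same subspace $E$ and the same noise. Each term in \eqref{eq:cover} therefore changes by $O(\varepsilon+L_n\bar\Delta/\varepsilon)$ when $Z$ is replaced by $W_n$.
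\end{proof}

\subsubsection*{Induction}
Put $\eta=\varepsilon(1+|\zeta|+|\zeta_0|)$. By \eqref{eq:shift}, if exactly one of the inequalities $q(x)\le0$ and $q(x+\varepsilon\zeta)+\varepsilon\zeta_0\le0$ holds, then $x\in S(\eta)$. If exactly one of $\ip xu$ and $\ip{x+\varepsilon\zeta}u$ belongs to $J$, then $\ip xu$ is within $\eta$ of an endpoint of $J$. The variable $\eta$ is independent of $W_n$ and $Z$, and $\E\eta\lesssim\varepsilon$. Conditioning on $\eta$ and using Lemma~\ref{lemma:shell} and \eqref{eq:slab}, we obtain
$$
|P(W_n\in D)-p(W_n)|+|P(Z\in D)-p(Z)|\lesssim\varepsilon+L_n\bar\Delta/\varepsilon,
$$
where $p$ is defined in Proposition~\ref{prp:smooth}. That proposition bounds $|p(W_n)-p(Z)|$ by the same quantity. Taking the supremum over $D$, we conclude that
\begin{equation}\label{eq:rec}
\Delta_n\le C_1\Bigl(\varepsilon+\frac{L_n\bar\Delta}\varepsilon\Bigr)
\end{equation}
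whenever \eqref{eq:eps} holds, with an absolute constant $C_1\ge1$.

We prove by induction on $n$ that $\Delta_n\le80C_1^2L_n$. Take $\varepsilon=40C_1L_n$. If $\varepsilon>1/2$, then $80C_1^2L_n>1$ and there is nothing to prove; this includes the case $n=1$. Otherwise \eqref{eq:eps} holds. The induction hypothesis and $L_N\le10L_n$ give $\bar\Delta\le800C_1^2L_n$, so \eqref{eq:rec} yields
$$
\Delta_n\le40C_1^2L_n+\bar\Delta/40\le60C_1^2L_n.
$$
Theorem~\ref{thm:main} is proved.\qed

\subsection{Proof of Theorem~\ref{thm:lower}}
In this subsection, $k=d-1$. Let $\theta=\pm1$ with equal probabilities, let $G$ be an independent standard Gaussian vector in $\R^k$, and put
$$
X=\bigl(\theta,(1+\theta/2)^{1/2}G\bigr).
$$
This vector has zero mean and identity covariance. By Minkowski's inequality, $\mu_4\le(1+\frac32\sqrt3)^2<13$. Let $Y$ be the first coordinate of $W_n$. Half-spaces are monotone limits of balls and $Y$ has an atom of order $n^{-1/2}$, so the supremum in the theorem is at least $c/\sqrt n$. We may therefore assume that $k$ exceeds a large absolute constant.

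The squared norm of the last $k$ coordinates of $W_n$ can be written as $(1+Y/(2\sqrt n))H$, where $H$ is independent of $Y$ and has the chi-square density $p_k$ with $k$ degrees of freedom. Fix $M\ge1$, put $s=M\sqrt k$ and consider the ball
$$
D=\{x:|x-se_1|^2\le s^2+k-2s\},
$$
where $e_1$ is the first coordinate vector. Let $a(y)=k+2s(y-1)-y^2$. Then $W_n\in D$ if and only if $(1+Y/(2\sqrt n))H\le a(Y)$. For fixed $H$, this condition restricts $Y$ to an interval. The one-dimensional Berry--Esseen theorem gives
\begin{equation}\label{eq:lower}
P(Z\in D)-P(W_n\in D)=\E\psi(Z_1)+O(n^{-1/2}),
\end{equation}
with an absolute implied constant, where $Z_1$ is standard normal and
$$
\psi(y)=P(H\le a(y))-P\Bigl(\Bigl(1+\frac y{2\sqrt n}\Bigr)H\le a(y)\Bigr).
$$
We use two facts about $p_k$. It increases on $[0,k-2]$, and $\sqrt k\,p_k(k+x\sqrt k)\to e^{-x^2/4}/\sqrt{4\pi}$ locally uniformly as $k\to\infty$.

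Clearly, $\psi(y)\ge0$ for $y\ge0$. Let $1\le y\le1+1/M$ and let $k$ be large. Then $\psi(y)$ is the probability that $H$ belongs to an interval of length at least $k/(8\sqrt n)$ contained in $[k-4\sqrt k,k+2\sqrt k]$. These values of $y$ contribute at least $(c/M)\sqrt{k/n}$ to $\E\psi(Z_1)$.

Now let $-\sqrt n\le y<0$. If $a(y)\le0$, then $\psi(y)=0$. Otherwise
$$
|\psi(y)|\le P\bigl(a(y)<H\le a(y)+k|y|/\sqrt n\bigr).
$$
The right endpoint is at most $k-2s$, because $k/\sqrt n\le s$. For large $k$, it follows that
$$
|\psi(y)|\le\frac{k|y|}{\sqrt n}\,p_k(k-2M\sqrt k)\lesssim|y|e^{-M^2}\sqrt{k/n}.
$$
The values $y<-\sqrt n$ contribute $O(n^{-1/2})$. Hence the difference in \eqref{eq:lower} is at least
$$
\Bigl(\frac cM-Ce^{-M^2}\Bigr)\sqrt{\frac kn}-\frac C{\sqrt n}.
$$
We choose $M$ so that the bracket is positive and then take $k$ sufficiently large. Theorem~\ref{thm:lower} is proved.\qed

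\end{document}
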